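\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sfg}{\mathsf{g}}
\newcommand{\sfh}{\mathsf{h}}
\newcommand{\sfk}{\mathsf{k}}
\newcommand{\sfw}{\mathsf{w}}
\newcommand{\sfO}{\mathsf{O}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
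\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{trace}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\wick}[1]{{:}\,#1\,{:}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[From Schr\"odinger to Vlasov--Poisson]{The Schr\"odinger Equation with Coulomb Interaction\\ and its Vlasov--Poisson Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the three-dimensional Vlasov--Poisson equation from the $N$-body Schr\"odinger equation with the Coulomb or Newton potential, without cutoff and on arbitrary finite time intervals, for mixed states with a smooth phase-space profile. This is done (1) for factorized states, whenever $\hbar\to0$ and $N\hbar^2/\log N\to\infty$, and (2) for fermions in the scaling $\hbar\sim N^{-1/3}$. We also prove (3) that for the potentials $\pm|x|^{-\alpha}$ with $\alpha<1/2$ the Vlasov limit holds with no relation between $N$ and $\hbar$. The convergence is quantitative and holds in trace norm. The proofs count excitations in a square root of the density operator, and use dispersion to limit the number of excitations created by close encounters.
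\end{abstract}


\maketitle

\section{Introduction}

Let $N$ identical quantum particles in $\bR^3$ be coupled by a pair potential $V$ of strength $1/N$. In dimensionless variables, their density operator solves
\be\label{vN}
i\hbar\partial_tR_N=[\cH_N,R_N],\qquad \cH_N:=-\tfrac12\hbar^2\sum_{j=1}^N\Delta_{j}+\frac1N\sum_{j<l}V(X_j-X_l).
\ee
When $N$ is large and $\hbar$ is small, a typical particle should be described by the Vlasov equation
\be\label{Vl}
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad U:=V*\rho_f,\quad\rho_f:=\int f\,dv.
\ee
Golse and Paul \cite{GP} justified this limit, with no relation between $N$ and $\hbar$, when $\nabla V$ is bounded and Lipschitz continuous. They pointed to the Coulomb potential as the most important case left open. Here we take
\[
V(x)=\pm|x|^{-\alpha},\qquad0<\alpha\le1.
\]
Our main interest is $\alpha=1$, for which \eqref{Vl} is the Vlasov--Poisson equation.

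For regular potentials the joint limit goes back to \cite{NS,Spohn}. Mean-field estimates that are uniform in $\hbar$ can be found in \cite{GMP,GPP}; see also \cite{GLW} for an approach by relative entropy. Fermions with $\hbar=N^{-1/3}$ are treated in \cite{BPS,BJPSS}.

For the Coulomb potential, the mean-field limit at fixed $\hbar$ (see \cite{KP}) and the limit from Hartree to Vlasov--Poisson (see \cite{LP,LS}) are both known. The constants in the former grow exponentially with $1/\hbar$, so that combining them allows at best logarithmically small $\hbar$. Beyond this, the joint limit has been proved for monokinetic data \cite{GP22} and for a potential with an $N$-dependent cutoff \cite{CLL}. For fermions there is also a derivation of the Hartree--Fock equation that is conditional on bounds for its solution \cite{PRSS}. The work closest to ours is that of Chong, Lafleche and Saffirio \cite{CLS}. They treat mixed states of fermions for $\alpha<1/2$ and $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$. For $1/2\le\alpha\le1$ they need either a cutoff or a time interval that shrinks with $\hbar$.

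The classical mean-field limit has advanced quickly. Square-integrable forces are treated in \cite{BDJ}, a range of stronger sub-Coulomb forces in \cite{DJ}, and all $\alpha<1$ in the presence of a vanishing noise in \cite{NN}. The repulsive Coulomb case is proved in \cite{HL} on a short time interval. These results do not include the quantum dynamics.

Our first result, Theorem \ref{T1}, derives the Vlasov--Poisson equation for factorized mixed states as soon as $N\hbar^2\gg\log N$. If $\hbar\ge N^{-1/2+\eta}$ for some $\eta>0$, the error in trace norm is $O(\hbar^2+\sqrt{\log N/N})$. Our second result, Theorem \ref{T2}, derives it for mixed states of fermions with $\hbar\sim N^{-1/3}$, with error $O(\hbar)$. Both results hold for either sign of the potential and on any finite time interval. Our third result, Theorem \ref{T3}, has no condition linking $N$ and $\hbar$, as in \cite{GP}, and allows the singularities $\alpha<1/2$. To our knowledge all three are new. We do not reach the Coulomb case with $N\hbar^2\lesssim\log N$; see Section \ref{S-Rmk}.

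The next section contains the precise statements and an outline of the method.

\section{Main Results}

Set $\fH:=L^2(\bR^3)$. The trace and Hilbert--Schmidt norms are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$, and $R_N^{\mathbf n}$ is the $n$-particle marginal of $R_N$, with trace one. The Weyl quantization $\Op(\mathsf a)$ of a symbol $\mathsf a$ has kernel
\[
(2\pi\hbar)^{-3}\int\mathsf a\big(\tfrac12(X+X'),v\big)e^{iv\cdot(X-X')/\hbar}\,dv.
\]
Throughout, $N\ge2$, $0<\hbar\le1$, and $f$ is a probability density that solves \eqref{Vl} on $[0,T]$ and is $C^\infty$ with compact support in $[0,T]\times\bR^6$. For $\alpha=1$, every nonnegative $f^{in}\in C_c^\infty(\bR^6)$ of mass one generates such a solution for every $T$ and either sign \cite{Pf,Sch}. Constants $C$ never depend on $N$, $\hbar$ or $t\in[0,T]$.

\subsection{From Factorized States to the Vlasov--Poisson Equation}

Assume that $f^{in}=(g^{in})^2$ with $g^{in}\in C_c^\infty(\bR^6;\bR)$. Let $g(t)$ be $g^{in}$ transported along the characteristics of \eqref{Vl}, so that $f=g^2$. Set
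\[
S_\hbar(t):=(2\pi\hbar)^{3/2}\Op(g(t)),\qquad R_\hbar(t):=S_\hbar(t)^2.
\]
Then $R_\hbar(t)$ is a density operator. Its Wigner function is $f(t)+O(\hbar^2)$ in the Schwartz class $\cS$.

\begin{Thm}\label{T1}
Let $0<\alpha\le1$. Let $S$ be an operator on $\fH$ with $\|S\|_2=1$, let $R_N$ solve \eqref{vN} with $R_N(0)=(SS^*)^{\otimes N}$, and set
\[
\eps:=\|S-S_\hbar(0)\|_2+\hbar^2+\sqrt{\frac{\log(e/\hbar)}N}.
\]
For each integer $\ell\ge1$ there is a constant $C$, depending only on $\ell,\alpha,T$ and $g$, such that
\[
\big\|R_N^{\mathbf n}(t)-R_\hbar(t)^{\otimes n}\big\|_1\le C\sqrt n\,\Big(\eps+\big(\eps/\hbar\big)^\ell\Big)
\]
for all $t\in[0,T]$ and $1\le n\le N$.
\end{Thm}

For fixed $n$, the right-hand side tends to zero if $\hbar\to0$, $N\hbar^2/\log N\to\infty$ and $\|S-S_\hbar(0)\|_2=o(\hbar)$. The trace norm dominates the $L^1$ distance between Husimi functions. Hence the Husimi function of $R_N^{\mathbf n}(t)$ then converges to $f(t)^{\otimes n}$ in $L^1$. The rate stated in the introduction follows by taking $S=S_\hbar(0)$ and $\ell$ large.

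\subsection{From Fermions to the Vlasov--Poisson Equation}

Fix $\kappa>0$ and let $(2\pi\hbar)^3N=\kappa$. The Pauli principle requires $\kappa f\le1$. We assume that
\[
\kappa f^{in}=\sin^2\vartheta^{in},\qquad\vartheta^{in}\in C_c^\infty(\bR^6;\bR).
\]
This holds, for instance, if $f^{in}=(g^{in})^2$ as above and $\kappa\|f^{in}\|_{L^\infty}<1$. Let $\vartheta(t)$ be $\vartheta^{in}$ transported along the characteristics of \eqref{Vl}, and set
\[
\omega(t):=\sin^2\big(\Op(\vartheta(t))\big).
\]
Then $0\le\omega\le1$, and the Wigner function of $\omega(t)/N$ is $f(t)+O(\hbar^2)$ in $\cS$ (see Section \ref{S-F1}). Let $\mathbf R_\omega$ be the quasi-free density operator on the fermionic Fock space with one-particle density $\omega$. In this state the eigenmodes of $\omega$ are occupied independently, with probabilities equal to the eigenvalues.

\begin{Thm}\label{T2}
Let $\alpha=1$ and $K\ge0$. Let $R_N$ solve \eqref{vN}, where $R_N(0)$ is a density operator on the antisymmetric subspace of $\fH^{\otimes N}$ such that $R_N(0)\le N^K\mathbf R_{\omega(0)}$. Then, for all $t\in[0,T]$,
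\[
\big\|R_N^{\mathbf 1}(t)-\omega(t)/N\big\|_1\le C\hbar.
\]
Moreover, for each $n$ and all operators $O_1,\dots,O_n$ on $\fH$ of norm at most one,
\[
\Big|\Tr\big(R_N^{\mathbf n}(t)\,O_1\otimes\dots\otimes O_n\big)-\prod_{j=1}^n\Tr\big(O_j\,\omega(t)/N\big)\Big|\le C_n\hbar.
\]
The constants depend only on $K,\kappa,T,\vartheta$ (and $n$).
\end{Thm}

The basic example is the canonical state, that is, the normalized $N$-particle block of $\mathbf R_{\omega(0)}$. Under $\mathbf R_{\omega(0)}$ the particle number is a sum of independent Bernoulli variables, with mean $N+O(N^{1/3})$ and variance of order $N$. By the local central limit theorem it equals $N$ with probability at least $cN^{-1/2}$. Thus the hypothesis holds with $K=1$ for large $N$.

\subsection{Weaker Singularities, with No Relation Between $N$ and $\hbar$}

\begin{Thm}\label{T3}
Let $0<\alpha<1/2$, and let $R_N$ solve \eqref{vN} with $R_N(0)=R_\hbar(0)^{\otimes N}$. There are constants $\gamma=\gamma(\alpha)>0$ and $C=C(\alpha,T,g)$ such that
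\[
\big\|R_N^{\mathbf n}(t)-R_\hbar(t)^{\otimes n}\big\|_1\le C\sqrt n\,\big(\hbar^2+N^{-\gamma}\big)
\]
for all $N\ge2$, $0<\hbar\le1$, $1\le n\le N$ and $t\in[0,T]$.
\end{Thm}

\subsection{Remarks}\label{S-Rmk}

The statement one would most like to have is Theorem \ref{T3} for $\alpha=1$, and we do not prove it. Letting $\hbar\to0$ first in that statement leads to the classical mean-field limit for the Coulomb force. To our knowledge, this is open for general data beyond the short times of \cite{HL}. Our theorems also require smooth mixed initial states, whereas \cite{GP} allows rough data and pure states.

The proofs represent $R_N$ by a vector in a doubled space, as is done for fermions in \cite{BJPSS,CLS}. We then count the excitations of this vector by the method of Pickl \cite{Pickl,KP}; for the combination of purification and counting, see also \cite{LW}. If $\nu$ is the number of excitations, the direct estimates give, schematically,
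\be\label{scheme}
\dot\nu\lesssim\nu+\hbar^{-1/2}\nu^{1/2}+\frac{\nu^{3/2}}{\sqrt N\hbar}.
\ee
The middle term comes from the creation of pairs by the Coulomb singularity, and it allows $\nu\sim1/\hbar$. The last term is harmless only while $\nu\lesssim N\hbar^2$. So \eqref{scheme} closes for $N\hbar^3\gg1$, and fails exactly at the fermionic scaling. Our task is to improve the middle term, using the fact that newly created excitations move apart.

For factorized states, we add to the number of excitations a bounded multiplier that increases along free transport. This replaces $1/\hbar$ by $\log(e/\hbar)$. The multiplier is adapted from the commutator proofs \cite{JLT,AL} of the velocity averaging lemma \cite{GLPS}. For fermions, we instead remove the pair creation at frequencies of order $1/\hbar$ by a normal form correction, which gains a small power of $\hbar$. In the classical problem, related gains from Morawetz multipliers and from time averaging are used in \cite{NN,DJ}. The proof of Theorem \ref{T3} uses a norm approximation of Bogoliubov type, as in \cite{LNS}; the approximate flows of \cite{DJ} are a classical counterpart.

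\section{Notation and Two Lemmas}

\subsection{Smoothing the Potential}

In \eqref{vN}, replace $V$ by its convolution with a centred Gaussian of width $\lambda\le\hbar$. By Hardy's inequality, the resulting Hamiltonians converge to $\cH_N$ strongly on $H^2(\bR^{3N})$ as $\lambda\to0$. Hence the solutions converge in trace norm, and it suffices to prove the theorems uniformly in $\lambda$. From now on $V$ is the smoothed potential, which is bounded, while $f$ and $U$ are unchanged. Thus
\[
V(x)=\int\hat V(k)e^{ik\cdot x}dk,\qquad\hat V(k)=\pm c_\alpha|k|^{\alpha-3}e^{-\lambda^2|k|^2},\qquad|V(x)|\le1+|x|^{-1},
\]
and $V*\rho_f-U=O(\hbar^2)$ in $C_b^\infty$. We shall use the bounds
\be\label{Hardy}
\|V(\cdot-X)\varphi\|\le\|\varphi\|+2\|\nabla\varphi\|,\qquad\|V^2*\rho\|_{L^\infty}\le C\|\rho\|_{L^1\cap L^\infty}.
\ee

\subsection{Hilbert--Schmidt Operators}

Write $X=x+\hbar y/2$ and $X'=x-\hbar y/2$. We identify a Hilbert--Schmidt operator with kernel $K(X,X')$ with the function $\hbar^{3/2}K(X,X')$ of $(x,y)$. This is a unitary identification with $\fK:=L^2(\bR^3_x\times\bR^3_y)$. It sends $(2\pi\hbar)^{3/2}\Op(\mathsf a)$ to $(2\pi)^{-3/2}\int\mathsf a(x,v)e^{iv\cdot y}dv$, and it turns $\hbar^{-1}[-\frac12\hbar^2\Delta,\,\cdot\,]$ into
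\[
\sfT:=-\nabla_x\cdot\nabla_y.
\]
Set $\xi:=-i\nabla_x$, $\la y\ra:=(1+|y|^2)^{1/2}$ and $\mu(k):=\min(|k|,1/\hbar)$. A family $(\psi_k)_{k\in\bR^3}$ in $\fK$ is called \emph{admissible} if its Fourier transform in $x$ satisfies
\[
|\hat\psi_k(\xi,y)|\le C\la\xi-k\ra^{-5}\la y\ra^{-5}.
\]

\begin{Lem}\label{L-Bessel}
If $(\psi_k)$ is admissible, then $\|\psi_k\|\le C$ and
\[
\int|\psi_k\ra\la\psi_k|\,dk\le C\la y\ra^{-5},\qquad\int\mu(k)|\psi_k\ra\la\psi_k|\,dk\le C(1+\mu(\xi))\la y\ra^{-5}.
\]
\end{Lem}

\begin{proof}
By the Cauchy--Schwarz inequality,
\[
|\la\psi_k,\psi\ra|^2\le C\iint\la\xi-k\ra^{-5}\la y\ra^{-5}|\hat\psi(\xi,y)|^2\,d\xi\,dy.
\]
Integrate in $k$, using $\mu(k)\le\mu(\xi)+|k-\xi|$ for the second bound.
\end{proof}

\subsection{Number Operators and Weights}

Each proof involves a number operator $\cN$ with eigenvalues $\nu\in\{0,1,2,\dots\}$. We write $Y=O(\beta(\nu))$ if $Y$ changes $\cN$ by at most a fixed amount and $\|Y1_{\cN=\nu}\|\le C\beta(\nu)$ for all $\nu$. All the functions $\beta$ below change by a bounded factor when $\nu$ changes by one. Hence this notation is compatible with products and adjoints, and it implies $|\la\Phi,Y\Phi\ra|\le C\la\Phi,\beta(\cN)\Phi\ra$.

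Let $M:=N\hbar^2$. Given $\Lambda\in[1,M]$ and an integer $\ell\ge1$, define
\[
F(\nu):=\Big(\frac{\nu+\Lambda}{\nu+\Lambda+M}\Big)^\ell,\qquad\Theta(\nu):=(\nu+\Lambda)\Big(1+\frac\nu M\Big).
\]
Direct computation gives
\be\label{F}
0<\Theta F'\le\ell F,\qquad|F''(\nu)|\le\frac{2\ell F'(\nu)}{\nu+\Lambda},\qquad F(\nu)\ge\Big(\frac{\min(\nu,M)}{3M}\Big)^\ell.
\ee
Constants may depend on $\ell$.

A family of operators $(B_k)$, all lowering $\cN$ by the same amount, is called \emph{regular} if
\[
\sup_k\|B_k\Phi\|^2+\int\|B_k\Phi\|^2dk\le C\|\cN^{1/2}\Phi\|^2,\qquad B_kB_k^*\le B_k^*B_k+C.
\]

\begin{Lem}\label{L-Pair}
Let $(B_k)$ and $(B'_k)$ be regular, and let $Y=\int\sfw(k)B'_kB_k\,dk$. Set $[\sfw]:=\|\sfw\|_{L^1(|k|\le1)}+\|\sfw\|_{L^\infty(|k|\ge1)}$. Then
\[
|\la\Phi',Y\Phi\ra|\le C[\sfw]\,\|(\cN+1)^{1/2}\Phi'\|\,\|\cN^{1/2}\Phi\|+C\|\Phi'\|\int_{|k|\ge1}|\sfw(k)|\,\|B_k\Phi\|\,dk.
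\]
In particular, $Y=O\big([\sfw](\nu+1)+\|\sfw\|_{L^2(|k|\ge1)}\sqrt{\nu+1}\big)$.
\end{Lem}

\begin{proof}
One has $|\la\Phi',B'_kB_k\Phi\ra|\le(\|B'_k\Phi'\|+C\|\Phi'\|)\|B_k\Phi\|$. Use the pointwise bounds for $|k|\le1$, and the Cauchy--Schwarz inequality in $k$ for $|k|\ge1$.
\end{proof}

The function $\sfw$ will always be $\hat V\mu$ times a cutoff. Note that $[\hat V\mu]\le C$.

\section{Proof of Theorem \ref{T1}}\label{S-T1}

We may assume that $\eps\le\hbar$, since otherwise the estimate is trivial. Set $\Lambda:=N\eps^2$. Then $\log(e/\hbar)+N\hbar^4\le\Lambda\le M$.

\subsection{Step 1: a Square Root of $R_N$}

Let $\Psi(t):=e^{-it\cH_N/\hbar}S^{\otimes N}e^{it\cH_N/\hbar}$, so that $R_N=\Psi\Psi^*$. This is a unit vector in the symmetric subspace of $\fK^{\otimes N}$, where we work from now on. It solves $i\partial_t\Psi=\cL\Psi$, with
\[
\cL=\dG(\sfT)+\frac1N\sum_{j<l}w_{jl},\qquad w_{12}:=\frac{V(X_1-X_2)-V(X'_1-X'_2)}\hbar.
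\]
Here $\dG(Y):=\sum_jY_j$. We write $\bE[Y]:=\la\Psi(t),Y\Psi(t)\ra$.

Let $\phi(t)\in\fK$ be the unit vector identified with $S_\hbar(t)$. It is bounded in $\cS$, and the transport equation for $g$ becomes $i\partial_t\phi=(\sfT+y\cdot\nabla U)\phi$. Since $g$ is real, $|\phi|$ is even in $y$. Therefore $X$ and $X'$ have the same density under $|\phi|^2$, namely
\[
\rho_\hbar(X)=\int|\phi(X-\hbar y/2,y)|^2dy=\rho_f(X)+O(\hbar^2)\quad\text{in }\cS.
\]
Define
\[
\bar w:=\frac{V*\rho_\hbar(X)-V*\rho_\hbar(X')}\hbar,\qquad h:=\sfT+\frac{N-1}N\bar w,\qquad W_{12}:=w_{12}-\bar w_1-\bar w_2.
\]
Then $\cL=\dG(h)+N^{-1}\sum_{j<l}W_{jl}$. By Taylor's formula,
\be\label{res}
r:=i\partial_t\phi-h\phi\quad\text{satisfies}\quad\|r\|\le C(\hbar^2+N^{-1}).
\ee

Let $p:=|\phi\ra\la\phi|$, $q:=1-p$ and $\cN:=\dG(q)$. Since $\|\phi\|$ is constant, $\la\phi,r\ra$ is real, and so
\be\label{qdot}
\partial_tq+i[\tilde h,q]=0,\qquad\tilde h:=h+|qr\ra\la\phi|+|\phi\ra\la qr|.
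\ee
One has $p_1w_{12}p_1=p_1\bar w_2$ and $\la\phi,\bar w\phi\ra=0$. Together with \eqref{Hardy}, this gives
\be\label{Wp}
p_1W_{12}p_1=0,\qquad\|W_{12}p_1\|\le C/\hbar.
\ee

\subsection{Step 2: Decomposition of the Generator}

For $\psi\in\fK$ set $B(\psi):=N^{-1/2}\dG(|\phi\ra\la q\psi|)$. These operators commute with each other and lower $\cN$ by one. In terms of bosonic creation and annihilation operators, $B(\psi)=N^{-1/2}a^*(\phi)a(q\psi)$. Hence
\be\label{Bb}
B(\psi)^*B(\psi)\le\dG(|q\psi\ra\la q\psi|),\qquad[B(\psi),B(\psi)^*]\le\|\psi\|^2.
\ee

Insert $p_j+q_j$ and $p_l+q_l$ on both sides of $W_{jl}$. By \eqref{Wp},
\be\label{dec}
\cL=\cL_0+\cL_1+\cL_1^*+\cA+\cA^*,
\ee
where $\cL_0:=\dG(\tilde h)+\cX+\cQ$, $\cL_1:=\cC-\sqrt NB(r)$, and
\begin{align*}
\cA&:=\frac1N\sum_{j<l}p_jp_lw_{jl}q_jq_l,&\cX&:=\frac1N\sum_{j\ne l}q_jp_lw_{jl}p_jq_l,\\
\cC&:=\frac1N\sum_{j\ne l}p_jq_lW_{jl}q_jq_l,&\cQ&:=\frac1N\sum_{j<l}q_jq_lW_{jl}q_jq_l.
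\end{align*}
The operators $\cL_1$ and $\cA$ lower $\cN$ by one and two, respectively. By \eqref{qdot}, the derivation $\partial_0:=\partial_t+i[\cL_0,\,\cdot\,]$ annihilates every function of $\cN$.

Introduce the functions
\[
\sigma_k:=\frac{2i}\hbar e^{ik\cdot x}\sin\big(\tfrac12\hbar k\cdot y\big),\qquad\tau_k:=e^{ik\cdot x}\cos\big(\tfrac12\hbar k\cdot y\big).
\]
Then $w_{12}=\int\hat V(k)(\sigma_k\otimes\tau_{-k}+\tau_k\otimes\sigma_{-k})\,dk$. It follows that
\be\label{AX}
\cA=\int\hat V(k)B(\sigma_k\phi)B(\tau_{-k}\phi)\,dk,\qquad\cX=\Big(1-\frac\cN N\Big)\dG(\mathsf e),
\ee
where $\mathsf e:=\int\hat V(k)(|q\sigma_k\phi\ra\la q\tau_k\phi|+|q\tau_k\phi\ra\la q\sigma_k\phi|)\,dk$.

Since $|\sigma_k|\le2\mu(k)\la y\ra$, the families $\sigma_k\phi/\mu(k)$ and $\tau_k\phi$ are admissible. Lemma \ref{L-Bessel} gives $\|\mathsf e\|\le C[\hat V\mu]\le C$. By \eqref{Bb} and the same lemma, the family $B(Y\psi_k)$ is regular whenever $(\psi_k)$ is admissible and $\|Y\|\le1$.

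\subsection{Step 3: a Multiplier with a Positive Commutator}

Set $\la\xi,y\ra_*:=(1+|\xi|^2+|y|^2)^{1/2}$, and define
\[
m:=\frac{\xi\cdot y}{\la y\ra\,\la\xi,y\ra_*\,\la\hbar\xi\ra},\qquad\cM:=\dG(qmq),\qquad\cD:=\dG\big(q\,\mu(\xi)\la y\ra^{-3}q\big).
\]
The operators $\xi$ and $y$ commute, so $m$ is self-adjoint. Both $\cM$ and $\cD$ commute with $\cN$. One checks that
\be\label{mb}
|m|\le1,\qquad|\xi|\,|m|\le1/\hbar,\qquad|y|\,|\nabla_\xi m|\le C.
\ee

\begin{Lem}\label{L-M}
The following estimates hold.
\begin{itemize}
\item[(a)] $\partial_0\cM\ge\frac12\cD-C\Theta(\cN)$.
\item[(b)] $\cL_1$ and $[\cL_1,\cM]$ are $O(\Theta(\nu))$.
\item[(c)] For $Y=\cA$ and for $Y=[\cA,\cM]$,
\[
|\la\Phi',Y\Phi\ra|\le C\|(\cN+\Lambda)^{1/2}\Phi'\|\,\|(\cN+\cD)^{1/2}\Phi\|.
\]
\end{itemize}
\end{Lem}

\begin{proof}
(a) By \eqref{qdot}, $\partial_0\cM=\dG(q\,i[\tilde h,m]\,q)+i[\cX+\cQ,\cM]$. The kinetic term gives $i[\sfT,m]=\xi\cdot\nabla_ym$, and
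\begin{align*}
\la\hbar\xi\ra\,\xi\cdot\nabla_ym&=\frac{|\xi|^2\la y\ra^2-(\xi\cdot y)^2}{\la y\ra^3\la\xi,y\ra_*}-\frac{(\xi\cdot y)^2}{\la y\ra\la\xi,y\ra_*^3}\\
&\ge\frac{|\xi|^2}{\la y\ra^3\la\xi,y\ra_*}-1\ge\frac{|\xi|}{\la y\ra^3}-2.
\end{align*}
The last step uses $|\xi|^2/\la\xi,y\ra_*\ge|\xi|-\la y\ra$. Thus $i[\sfT,m]\ge\frac12\mu(\xi)\la y\ra^{-3}-2$.

Next, $[e^{ik\cdot x},m]=e^{ik\cdot x}(m(\xi,y)-m(\xi+k,y))$ and $|\sigma_k|\le|k||y|$. So \eqref{mb} gives $\|[\sigma_k,m]\|\le C|k|^2$. Writing $V*\rho_\hbar=\int\hat U_\hbar(k)e^{ik\cdot x}dk$, one has $\bar w=\int\hat U_\hbar\sigma_k\,dk$ and $\int|k|^2|\hat U_\hbar|\,dk\le C$. Hence $\|[\bar w,m]\|\le C$. The operators $\tilde h-h$ and $\mathsf e$ are bounded, so they contribute at most $C\cN$.

Finally, apply \eqref{Hardy} in the variable $x_1$. With \eqref{mb} and \eqref{Wp}, this gives
\[
\|W_{12}q_1m_1\|\le\|W_{12}m_1\|+\|W_{12}p_1\|\le C\hbar^{-2}.
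\]
Therefore $\pm i[\cQ,\cM]\le C(N\hbar^2)^{-1}\sum_{j<l}q_jq_l\le C\cN^2/M$.

(b) If $\cN\Phi=\nu\Phi$ and $\cN\Phi'=(\nu-1)\Phi'$, then symmetry and \eqref{Wp} give
\[
|\la\Phi',\cC\Phi\ra|\le\frac{CN}\hbar\|q_2\Phi'\|\,\|q_1q_2\Phi\|\le C\nu\sqrt{\nu/M}\,\|\Phi'\|\,\|\Phi\|.
\]
The commutator $[\cC,\cM]$ has the same form as $\cC$, with the bounded operator $qmq$ inserted next to a factor $q$. It obeys the same bound. Also $[B(\psi),\cM]=B(mq\psi)$. By \eqref{res} and \eqref{Bb}, both $\sqrt NB(r)$ and $\sqrt NB(mqr)$ are $O(\sqrt{\Lambda(\nu+1)})$.

(c) By \eqref{AX}, $Y$ is a sum of at most two terms $\int\hat V\mu\,B'_kB(\psi_{\pm k})\,dk$ with $(B'_k)$ regular and $(\psi_k)$ admissible. Indeed, in $[\cA,\cM]$ only one of the two commuting factors is modified, and we put it on the left. By \eqref{Bb} and Lemma \ref{L-Bessel},
\[
\int\mu(k)\|B(\psi_k)\Phi\|^2dk\le C\|(\cN+\cD)^{1/2}\Phi\|^2.
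\]
On the other hand,
\[
\int_{|k|\ge1}\hat V(k)^2\mu(k)\,dk\le C\log(e/\hbar)\le C\Lambda.
\]
Insert these two bounds in the last term of Lemma \ref{L-Pair}, using the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Step 4: a Differential Inequality}

Define
\[
\cE:=F(\cN)-\frac1{2\ell}F'(\cN)\cM.
\]
Since $\pm\cM\le\cN$, \eqref{F} gives $\frac12F(\cN)\le\cE\le\frac32F(\cN)$. The operators $\cL-\dG(\sfT)$, $\cE$ and $\partial_t\cE+i[\dG(\sfT),\cE]$ are bounded for fixed $N,\hbar,\lambda$. We may therefore differentiate, and \eqref{dec} gives
\[
\frac d{dt}\bE[\cE]=-\frac1{2\ell}\bE[F'(\cN)\,\partial_0\cM]+2\operatorname{Re}\,i\,\bE\big[[\cL_1+\cA,\cE]\big].
\]
If $Y$ lowers $\cN$ by $j$, then
\begin{align*}
[Y,\cE]={}&\Big(F(\cN+j)-F(\cN)-\frac{F'(\cN+j)-F'(\cN)}{2\ell}\cM\Big)Y\\
&-\frac{F'(\cN+j)}{2\ell}[Y,\cM].
\end{align*}
By \eqref{F}, the coefficients of $Y$ and $[Y,\cM]$ commute with $\cN$ and are $O(F'(\nu))$. Set $\Psi_\nu:=1_{\cN=\nu}\Psi$. Lemma \ref{L-M} yields
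\begin{align*}
\frac d{dt}\bE[\cE]\le{}&-\frac1{4\ell}\bE[F'(\cN)\cD]+C\,\bE[(\Theta F')(\cN)]\\
&+C\sum_\nu F'(\nu)(\nu+\Lambda)^{1/2}\|\Psi_\nu\|\,\|(\cN+\cD)^{1/2}\Psi_{\nu+2}\|.
\end{align*}
By Young's inequality, the negative term absorbs the contribution of $\cD$ to the sum. Using \eqref{F} again, we find $\frac d{dt}\bE[\cE]\le C\,\bE[\cE]$.

\subsection{Step 5: Conclusion}

At $t=0$, the law of $\cN$ is binomial with mean $N\|qS\|^2\le\Lambda$. Its $\ell$-th moment is at most $C\Lambda^\ell$. Gronwall's inequality now gives
\[
\bE[F(\cN)]\le C(\Lambda/M)^\ell\qquad\text{on }[0,T].
\]
By the last inequality in \eqref{F}, $\bE[\min(\cN,M)]\le C\Lambda$ and $\bE[1_{\cN>M}]\le C(\Lambda/M)^\ell$. Since $\cN\le N$,
\[
\bE[\cN]/N\le C\big(\eps^2+(\eps/\hbar)^{2\ell}\big).
\]
One has $1-\bE[p_1\cdots p_n]\le n\bE[\cN]/N$. So the $n$-particle marginal of $|\Psi\ra\la\Psi|$ is within $2\sqrt{n\bE[\cN]/N}$ of $p^{\otimes n}$ in trace norm. Tracing out the variables $X'_j$, we obtain
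\be\label{toTr}
\big\|R_N^{\mathbf n}(t)-R_\hbar(t)^{\otimes n}\big\|_1\le2\sqrt{n\bE[\cN]/N}.
\ee
This proves the theorem.\qed

\section{Proof of Theorem \ref{T2}}

In this section $N$ is comparable to $\hbar^{-3}$ and $M$ to $\hbar^{-1}$. We may assume that $\hbar$ is small. Set
\[
L:=\hbar^{-\delta},\qquad\Lambda:=M/L.
\]
The exponent $\delta\in(0,\frac14]$ will be fixed in Step 5, independently of $\ell$. In particular, $\Lambda\ge c\hbar^{-3/4}$.

\subsection{Step 1: Semiclassical Calculus}\label{S-F1}

Let $\cP_b$ and $\cP_\cS$ be the classes of operators whose Weyl symbols are bounded in $C_b^\infty(\bR^6)$ and in $\cS(\bR^6)$, respectively, uniformly in $\hbar$ and $t$. We use the following standard facts \cite[Chapters 4 and 8]{Zw}.
\begin{itemize}
\item The class $\cP_b$ is an algebra of uniformly bounded operators. The symbol of a product is the Moyal product $\star$, which has the usual expansion in $\hbar$.
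\item The class $\cP_\cS$ is an ideal of $\cP_b$, with $[\cP_b,\cP_\cS]\subset\hbar\cP_\cS$. Its elements have Hilbert--Schmidt norm $O(\hbar^{-3/2})$.
\item (Beals' criterion.) An operator is in $\cP_b$ if, for each $j$, its $j$-fold commutators with $X$ and $\hbar\nabla$ have norm $O(\hbar^j)$.
\end{itemize}

Set $\theta:=\Op(\vartheta)$, $u:=\cos\theta$, $s:=\sin\theta$ and $\sfh:=-\frac12\hbar^2\Delta+U$. Thus $\omega=s^2$. Beals' criterion and Duhamel's formula give $e^{i\tau\theta}\in\cP_b$ for $|\tau|\le2$. Hence $u-1$, $s$, $\partial_tu$ and $\partial_ts$ lie in $\cP_\cS$.

The Poisson bracket of $\vartheta$ and $e^{i\tau\vartheta}$ vanishes, so Duhamel's formula also gives $e^{i\tau\theta}-\Op(e^{i\tau\vartheta})\in\hbar^2\cP_\cS$. Consequently $\omega$ has symbol $\kappa f+O(\hbar^2)$, and
\[
\rho_\hbar(X):=\omega(X,X)/N=\rho_f(X)+O(\hbar^2)\quad\text{in }\cS.
\]
The transport equation for $\vartheta$ gives $i\hbar\partial_t\theta-[\sfh,\theta]\in\hbar^3\cP_\cS$. By Duhamel's formula once more,
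\be\label{us}
i\hbar\partial_tu-[\sfh,u]\in\hbar^3\cP_\cS,\qquad i\hbar\partial_ts-[\sfh,s]\in\hbar^3\cP_\cS.
\ee

Let $\mathsf E$ be the exchange operator, with kernel $N^{-1}V(X-X')\omega(X,X')$. Its symbol is the convolution in $v$ of the symbol of $\omega$ with a function bounded by $C(N\hbar)^{-1}|v|^{-2}$. Thus $\mathsf E\in\hbar^2\cP_b$, and
\be\label{HF}
\sfh_{\mathrm{HF}}:=-\tfrac12\hbar^2\Delta+V*\rho_\hbar-\mathsf E\quad\text{satisfies}\quad\sfh_{\mathrm{HF}}-\sfh\in\hbar^2\cP_b.
\ee

\subsection{Step 2: Excitations and Their Generator}

We use the Araki--Wyss representation, as in \cite{BJPSS,CLS}. Let $a_1,a_2$ be the annihilation fields on the fermionic Fock space over $\fH\oplus\fH$. Let $\mathbb H_j$ be the second quantization of $\cH_N$ in the field $a_j$, with the coupling constant kept equal to $1/N$. For an operator $Y$ on $\fH$, write $(Ya)(X):=\int Y(X,X')a(X')\,dX'$. Define particle and hole fields $c,b$ by
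\[
\begin{pmatrix}c\\b^*\end{pmatrix}:=\sfO\begin{pmatrix}a_1\\a_2^*\end{pmatrix},\qquad\sfO:=\begin{pmatrix}u&-s\\s&u\end{pmatrix},
\]
and let $\cN:=\int(c^*c+b^*b)\,dX$.

The fields $c,b$ are the conjugates of $a_1,a_2$ by the unitary operator
\[
\mathbb U(t):=\exp\Big(\iint\theta(X,X')a_1^*(X)a_2^*(X')\,dX\,dX'-\text{h.c.}\Big).
\]
Their vacuum $\Omega(t)$ induces the state $\mathbf R_{\omega(t)}$ on the observables built from $a_1$. On these observables, the vector
\[
\Psi(t):=e^{-it(\mathbb H_1-\mathbb H_2)/\hbar}\Omega(0)
\]
therefore represents the evolution of $\mathbf R_{\omega(0)}$. We again write $\bE[Y]:=\la\Psi(t),Y\Psi(t)\ra$.

We pass to the frame moving with $\mathbb U(t)$. In this frame $c,b$ and $\Omega$ are fixed, and $\Psi(0)=\Omega$. Colons denote Wick ordering with respect to $c,b$. By Wick's theorem, the quadratic part of $\mathbb H_1-\mathbb H_2$ is the second quantization of $\sfh_{\mathrm{HF}}\oplus\sfh_{\mathrm{HF}}$ in the field $(a_1,a_2^*)$. In the moving frame this one-particle operator becomes
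\[
\sfO\sfh_{\mathrm{HF}}\sfO^*+i\hbar(\partial_t\sfO)\sfO^*=\sfh+\sfk,
\]
where
\[
\sfk=\big(i\hbar\partial_t\sfO-[\sfh,\sfO]\big)\sfO^*+\sfO(\sfh_{\mathrm{HF}}-\sfh)\sfO^*.
\]
By \eqref{us} and \eqref{HF}, $\|\sfk\|\le C\hbar^2$, and the off-diagonal entries of $\sfk$ lie in $\hbar^3\cP_\cS$. Up to a scalar, the generator of $\Psi$ is thus $\cL_0+\cW$, where
\begin{align*}
\cL_0&:=\frac1\hbar\int(c^*\sfh c-b^*\sfh b),\qquad\cW:=\frac1\hbar\int\wick{(c^*,b)\,\sfk\begin{pmatrix}c\\b^*\end{pmatrix}}+\cQ_1-\cQ_2,\\
\cQ_j&:=\frac1{2N\hbar}\iint V(X-X')\,\wick{a_j^*(X)a_j(X)a_j^*(X')a_j(X')}\,dX\,dX'.
\end{align*}
Since $V$ is bounded, $\cW$ is bounded relative to $\cN^2$. The original dynamics conserves the particle number, so all moments of $\cN$ are finite. The only other unbounded operator, $\cL_0$, commutes with $\cN$ and will act only on Schwartz kernels. This justifies the differentiations below.

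Each field splits as $a_j=\sff+\sfg^*$, where $\sff,\sfg$ are annihilation fields. For $j=1$, $\sff=uc$ and $\sfg^*=sb^*$. For $j=2$, $\sff^*=ub^*$ and $\sfg=-sc$. In both cases
\be\label{fg}
\int\|\sff(X)\Phi\|^2dX+\int\|\sfg(X)\Phi\|^2dX\le\|\cN^{1/2}\Phi\|^2,\qquad\|\sfg(X)\|^2=N\rho_\hbar(X).
\ee
The last identity holds because a smeared fermionic field has operator norm equal to the $L^2$ norm of the test function. It also gives
\be\label{gf}
\int\|\varphi(X)\sfg(X)\sff(X)\Phi\|\,dX\le\Big(N\int|\varphi|^2\rho_\hbar\Big)^{1/2}\|\cN^{1/2}\Phi\|.
\ee

For a Hilbert--Schmidt operator $Y$, define $B(Y)$ by
\[
B(Y)^*:=\iint Y(X,X')c^*(X)b^*(X')\,dX\,dX'.
\]
The operators $B(Y)$ commute with each other, and the anticommutation relations give
\be\label{Bf}
\|B(Y)\Phi\|\le\|Y\|_2\|\cN^{1/2}\Phi\|,\qquad[B(Y),B(Y)^*]\le\|Y\|_2^2.
\ee

\subsection{Step 3: the Terms That Change $\cN$}

Write $\cW=\cW_0+\cW_2+\cW_2^*+\cA+\cA^*$, where $\cW_0$ commutes with $\cN$, while $\cW_2$ and $\cA$ lower it by two and four.

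The contribution of $\sfk$ to $\cW_2$ is $B(Y)$ with $\|Y\|_2\le C\hbar^{1/2}$. The contribution of $\cQ_j$ is
\[
\frac1{N\hbar}\int\big(\sff^*(X)Y_X\sff(X)-\sfg^*(X)Y_X\sfg(X)\big)\,dX,
\]
with $Y_X:=\int V(X-X')\sfg(X')\sff(X')\,dX'$. By \eqref{Hardy} and \eqref{gf}, $Y_X=O(\sqrt{N(\nu+1)})$ uniformly in $X$. Hence \eqref{fg} gives
\be\label{W2}
\cW_2=O\big(\sqrt{\nu+1}+(\nu+1)^{3/2}M^{-1/2}\big)=O(\Theta(\nu)).
\ee

Let $e_k$ be multiplication by $e^{ik\cdot X}$. The pair-creating part of $\int e_ka_j^*a_j$ is $B(ue_ks)^*$ for $j=1$ and $B(se_ku)^*$ for $j=2$. Since $\hat V$ is even,
\begin{gather*}
\cA=\int\hat V(k)B(\Sigma_k)B(\Upsilon_{-k})\,dk,\\
\Sigma_k:=\frac{ue_ks-se_ku}{\hbar\sqrt N},\qquad\Upsilon_k:=\frac{ue_ks+se_ku}{2\sqrt N}.
\end{gather*}
Let $u^\zeta,s^\zeta$ be the symbols of $u,s$ evaluated at $(x,v+\zeta)$. Factoring out $e_{k/2}$ on both sides, one finds
\be\label{Xi}
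\begin{gathered}
ue_ks\pm se_ku=\Op\big(e^{ik\cdot x}\,\Xi^\pm_{\hbar k}\big),\\
\Xi^\pm_\zeta:=u^{\zeta/2}\star s^{-\zeta/2}\pm s^{\zeta/2}\star u^{-\zeta/2}.
\end{gathered}
\ee
The Schwartz seminorms of $\Xi^\pm_\zeta$, of $\partial_t\Xi^\pm_\zeta$ and of their $\zeta$-derivatives grow at most polynomially in $\zeta$, uniformly in $\hbar$. Moreover $\Xi_0^-=0$, because $u$ and $s$ commute. We also set
\[
J:=(1-\hbar^2\Delta)^{-2}.
\]
The fields $(Jc)(X)$ and $(Jb)(X)$ have operator norm $C\hbar^{-3/2}$.

\begin{Lem}\label{L-Reg}
The families $B(\Sigma_k)/\mu(k)$ and $B(\Upsilon_k)$ are regular.
\end{Lem}

\begin{proof}
The operators $ue_ks$ and $se_ku$ have Hilbert--Schmidt norm at most $C\sqrt N$. Up to a sign, $B(ue_ks)$ and $B(se_ku)$ are Fourier transforms of $\sfg(X)\sff(X)$. By \eqref{fg}, \eqref{Bf} and Plancherel's theorem, they form regular families after division by $\sqrt N$. This covers $\Upsilon_k$ for all $k$, and $\Sigma_k/\mu(k)$ for $|k|\ge1/\hbar$.

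For $|\zeta|\le1$, the symbols $\Xi^-_\zeta/|\zeta|$ are bounded in $\cS$. By \eqref{Xi}, the operators $\psi_k:=\Sigma_kJ^{-1}/|k|$ with $|k|\le1/\hbar$ therefore form an admissible family in $\fK$. In particular $\|\Sigma_k\|_2\le C|k|$. Apply Lemma \ref{L-Bessel} to the vector-valued function $(Jb)(X')c(X)\Phi$. This gives
\begin{align*}
\int_{|k|\le1/\hbar}\frac{\|B(\Sigma_k)\Phi\|^2}{|k|^2}\,dk&\le C\iint\Big\la\frac{X-X'}\hbar\Big\ra^{-5}\|(Jb)(X')c(X)\Phi\|^2\,dX\,dX'\\
&\le C\int\|c(X)\Phi\|^2\,dX.\qedhere
\end{align*}
\end{proof}

Choose a smooth radial function $0\le\chi\le1$ that equals one for $2/L\le|\zeta|\le L$, is supported in $1/L\le|\zeta|\le2L$, and has derivatives bounded by powers of $L$. Let $\cA_\chi$ be $\cA$ with the factor $\chi(\hbar k)$ inserted in the integral. One has
\[
\int\hat V^2\mu^2\,dk\le C/\hbar,\qquad\int(1-\chi(\hbar k))^2\hat V^2\mu^2\,dk\le C/(L\hbar).
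\]
Lemmas \ref{L-Pair} and \ref{L-Reg} then give
\be\label{Astat}
\cA=O(\nu+M),\qquad\cA-\cA_\chi=O(\nu+\Lambda).
\ee
It remains to deal with $\cA_\chi$, which is local at a scale close to $\hbar$.

\subsection{Step 4: Local Quartic Operators}

Define the wave packet fields $c_X:=\hbar^{3/2}(Jc)(X)$ and $b_X:=\hbar^{3/2}(Jb)(X)$, and the measure $d\fm:=\hbar^{-3}dX$. Then
\be\label{packet}
\|c_X\|+\|b_X\|\le C,\qquad\int(c_X^*c_X+b_X^*b_X)\,d\fm\le\cN.
\ee

\begin{Lem}\label{L-Comm}
Let $\beta(\nu):=\sqrt{(\nu+1)/M}+\nu/M$. Then $[\gamma,\cW]=O(\beta(\nu))$ for $\gamma=c_X$ and for $\gamma=b_X$, uniformly in $X$.
\end{Lem}

\begin{proof}
The term with $\sfk$ contributes an operator of norm at most $C\hbar$. The commutator $[\gamma,\cQ_j]$ is the sum of the single contractions. It is therefore a sum of terms
\[
\pm\frac1{N\hbar}\int\wick{a_j^*(X')a_j(X')\,\eta_{X'}}\,dX',
\]
where $\eta_{X'}$ is $a_j$ or $a_j^*$ smeared with $V(\cdot-X')\varphi$. Up to conjugation, $\varphi$ is $u$ or $s$ applied to the function $\hbar^{3/2}J(\cdot,X)$. Hence $\|\varphi\|+\|\hbar\nabla\varphi\|\le C$. By \eqref{Hardy}, the creation and annihilation parts of $\eta_{X'}$ have norm at most $n(X'):=\|V(\cdot-X')\varphi\|$, where
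\[
\sup n\le C/\hbar,\qquad\int n^2\rho_\hbar\le C.
\]
Expand $a_j=\sff+\sfg^*$. After Wick ordering, the terms have the form $\sff^*\eta\sff$, $\sfg^*\eta\sfg$, $\eta\sfg\sff$ or $\sff^*\sfg^*\eta$, with $\eta$ one of the two parts of $\eta_{X'}$. By \eqref{fg}, the integrals of the first two are $O((\nu+1)/\hbar)$. By \eqref{gf}, those of the last two are $O(\sqrt{N(\nu+1)})$. Divide by $N\hbar$ to conclude.
\end{proof}

Parametrize four points by $(x,y_1,y_2,z)\in\bR^{12}$ as follows:
\[
X_1=x+\tfrac\hbar2y_1,\quad X_1'=x-\tfrac\hbar2y_1,\quad X_2=x+\hbar z+\tfrac\hbar2y_2,\quad X_2'=x+\hbar z-\tfrac\hbar2y_2.
\]
For $G=G(x,y_1,y_2,z)$ in $\cS(\bR^{12})$, define
\[
I(G):=\hbar^{-5}\int\overline G\;b(X_2')c(X_2)b(X_1')c(X_1)\,dX_1\,dX_1'\,dX_2\,dX_2'.
\]
Let $G^\sharp$ be obtained by applying $J^{-1}$ to $G$ in each of the four points. In the variables $(x,y_1,y_2,z)$, the map $G\mapsto G^\sharp$ is a differential operator with constant coefficients, bounded uniformly in $\hbar$. Set
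\[
\tn G:=\sup\,(1+|x|+|y_1|+|y_2|+|z|)^{13}|G^\sharp|.
\]
With $(\gamma_1,\gamma_2,\gamma_3,\gamma_4):=(c_{X_1},b_{X_1'},c_{X_2},b_{X_2'})$, one has
\be\label{Ipack}
I(G)=\hbar\int\overline{G^\sharp}\,\gamma_4\gamma_3\gamma_2\gamma_1\,d\fm^4,\qquad d\fm^4=\hbar^{-3}\,dx\,dy_1\,dy_2\,dz.
\ee
Furthermore,
\be\label{Schur}
\int|G^\sharp|\,d\fm^4\le C\hbar^{-3}\tn G,\qquad\int|G^\sharp|\,d\fm^3\le C\tn G,
\ee
where in the second integral any one of the four points is held fixed.

\begin{Lem}\label{L-Loc}
For $G\in\cS(\bR^{12})$,
\begin{align}
I(G)&=O\big(\hbar^{-1/2}\|G^\sharp\|_{L^2}\sqrt{\nu+1}+\hbar\tn G(\nu+1)\big),\label{I1}\\
[I(G),\cW]&=\tn G\,O\big(\hbar^{-1/2}\sqrt{\nu+1}\,\beta(\nu)+\hbar^{-3/2}\big).\label{I2}
\end{align}
\end{Lem}

\begin{proof}
Write $I(G)=\hbar\int Y_{X_1}c_{X_1}\,d\fm$, with $Y_{X_1}:=\int\overline{G^\sharp}\gamma_4\gamma_3\gamma_2\,d\fm^3$. We estimate this cubic operator by normal ordering, a device that goes back to \cite{Bach}. By Wick's theorem, $Y_{X_1}Y_{X_1}^*$ is its vacuum expectation plus Wick-ordered terms. Each of these terms has a creation operator on the far left and an annihilation operator on the far right. Its other factors and its contractions are bounded by a constant. Therefore
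\[
\|Y_{X_1}^*\Phi'\|\le\|Y_{X_1}^*\Omega\|\,\|\Phi'\|+C\int|G^\sharp|\sum_{j=2}^4\|\gamma_j\Phi'\|\,d\fm^3.
\]
Since $\|J\|\le1$, one has $\|Y_{X_1}^*\Omega\|^2\le C\int|G^\sharp|^2\,d\fm^3$. Insert these bounds in
\[
|\la\Phi',I(G)\Phi\ra|\le\hbar\int\|Y_{X_1}^*\Phi'\|\,\|c_{X_1}\Phi\|\,d\fm.
\]
The Cauchy--Schwarz inequality, \eqref{packet} and \eqref{Schur} give \eqref{I1}.

For \eqref{I2}, move the four fields to the right through $\cW$:
\[
[\gamma_4\gamma_3\gamma_2\gamma_1,\cW]=\sum_{\emptyset\ne A\subset\{1,2,3,4\}}\pm\,\cW_A\prod_{j\notin A}\gamma_j.
\]
Here $\cW_A$ is the iterated graded commutator of $\cW$ with the fields $\gamma_j$, $j\in A$. By Lemma \ref{L-Comm} and \eqref{packet}, $\cW_A=O(\beta(\nu))$.

If $|A|\le3$, some field $\gamma_j$ remains on the right. By \eqref{packet} and \eqref{Schur},
\[
\hbar\int|G^\sharp|\,\|\gamma_j\Phi\|\,d\fm^4\le C\hbar^{-1/2}\tn G\,\|\cN^{1/2}\Phi\|,
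\]
which gives the first term in \eqref{I2}. If $|A|=4$, then $\cW_A$ is a scalar, because $\cW$ has degree four. Hence $|\cW_A|\le C\beta(0)\le C\hbar^{1/2}$, and \eqref{Schur} gives the second term.
\end{proof}

\subsection{Step 5: the Corrector}

Use \eqref{Xi} and substitute $\zeta=\hbar k$. This shows that $\cA_\chi=I(G)$, where
\[
G=c_\kappa\int\chi(\zeta)\,\frac{e^{-\lambda^2|\zeta|^2/\hbar^2}}{|\zeta|^2}\,e^{-i\zeta\cdot z}\,\check\Xi^-_\zeta(x,y_1)\,\check\Xi^+_{-\zeta}(x+\hbar z,y_2)\,d\zeta.
\]
Here $\check\Xi(x,y):=\int\Xi(x,v)e^{iv\cdot y}dv$, and $c_\kappa$ depends only on $\kappa$ and the sign of $V$. Integrate by parts in $\zeta$ to get decay in $z$. One finds that each Schwartz seminorm of $G$ and of $\partial_tG$ is bounded by $C$ times a power of $L$. The power depends only on the seminorm.

Since $[\cL_0,B(Y)^*]=B(\hbar^{-1}[\sfh,Y])^*$, every kernel $\tilde G\in\cS$ satisfies
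\be\label{L0I}
[I(\tilde G),\cL_0]=I\big((\hbar^{-1}P+P')\tilde G\big),
\ee
where
\begin{align*}
P&:=\nabla_z\cdot(\nabla_{y_1}-\nabla_{y_2}),\\
P'&:=-\nabla_x\cdot\nabla_{y_1}+\hbar^{-1}\big(U(X_1)-U(X_1')+U(X_2)-U(X_2')\big).
\end{align*}
The operator $P'$ is continuous on $\cS$, uniformly in $\hbar$. Let $\hat z,v_1,v_2$ be the Fourier variables of $z,y_1,y_2$. The operator $P$ has the real symbol $-\hat z\cdot(v_1-v_2)$. For $0<\eta\le1$, we take
\[
\tilde G:=(P+i\eta)^{-1}G,\qquad Z:=\hbar I(\tilde G).
\]

Integrating first along the direction of $\hat z$, one finds
\[
\int\frac{\eta^2\,\la v_1\ra^{-4}\,dv_1}{(\hat z\cdot(v_1-v_2))^2+\eta^2}\le\frac{C\eta}{|\hat z|}.
\]
The function $1/|\hat z|$ is locally integrable on $\bR^3$. So Plancherel's theorem gives $\|\eta\tilde G^\sharp\|_{L^2}^2\le CL^{C_0}\eta$, with an absolute exponent $C_0$. Fix $\eta:=L^{-C_0-1}$. Each derivative of the symbol of $(P+i\eta)^{-1}$ is bounded by a polynomial times a power of $1/\eta$. Thus there is an absolute exponent $C_1\ge1$ such that
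\[
\tn{\tilde G}+\tn{\partial_t\tilde G}+\tn{P'\tilde G}\le CL^{C_1}.
\]
We now fix $\delta:=1/(4C_1)$, so that the right-hand side is $C\hbar^{-1/4}$.

Recall that $\Lambda\ge c\hbar^{-3/4}$ and that $\Lambda$ is comparable to $1/(L\hbar)$. Lemma \ref{L-Loc} yields
\be\label{Z}
Z,\ \ \hbar I(\partial_t\tilde G),\ \ \hbar I(P'\tilde G)=O\big(\hbar^{1/2}(\nu+\Lambda)\big),
\ee
as well as
\begin{align*}
I(\eta\tilde G)&=O\big(\sqrt{\Lambda(\nu+1)}+\hbar^{3/4}(\nu+1)\big)=O(\Theta(\nu)),\\
[Z,\cW]&=O\big(\hbar^{1/4}\sqrt{\nu+1}\,(1+\nu/M)+\hbar^{-3/4}\big)=O(\Theta(\nu)).
\end{align*}
Since $P\tilde G=G-i\eta\tilde G$, it follows from \eqref{L0I} that
\be\label{Zdot}
\partial_tZ+i[\cL_0+\cW,Z]=-i\cA_\chi+O(\Theta(\nu)).
\ee

\subsection{Step 6: a Differential Inequality}

Let $F_4(\nu):=F(\nu+4)-F(\nu)$, and define
\[
\cE:=F(\cN)+F_4(\cN)Z+Z^*F_4(\cN).
\]
By \eqref{F} and \eqref{Z}, $\cE-F(\cN)=O(\hbar^{1/2}F(\nu))$. For small $\hbar$ we thus have $\frac12F(\cN)\le\cE\le\frac32F(\cN)$.

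By \eqref{F}, \eqref{W2} and \eqref{Astat},
\[
i[\cL_0+\cW,F(\cN)]=\big(iF_4(\cN)\cA_\chi+\text{h.c.}\big)+O(F(\nu)).
\]
By \eqref{Zdot}, the term in parentheses cancels against the derivative of $F_4(\cN)Z+Z^*F_4(\cN)$, up to an error $O(F(\nu))$. The only remaining terms are $i[\cW,F_4(\cN)]Z$ and its adjoint. By \eqref{F}, \eqref{W2}, \eqref{Astat} and \eqref{Z}, they are
\[
O\Big(\frac{F'(\nu)}{\nu+\Lambda}\,(\Theta(\nu)+M)\,\hbar^{1/2}(\nu+\Lambda)\Big)=O(F(\nu)),
\]
because $\hbar^{1/2}M\le\Lambda$. Hence $\frac d{dt}\bE[\cE]\le C\,\bE[\cE]$. Since $\cN\Psi(0)=0$, we obtain
\be\label{Ffin}
\bE[F(\cN)]\le CF(0)\le CL^{-\ell}\qquad\text{on }[0,T],\text{ for every }\ell.
\ee

\subsection{Step 7: Conclusion}

Let $M':=M/\sqrt L$. By \eqref{F} and \eqref{Ffin}, $\|1_{\cN>M'}\Psi\|\le CL^{-\ell/4}$. Let $O=O^*$ act on $\fH$, with $\|O\|\le1$, and set
\[
Y:=\int a_1^*Oa_1-\Tr(O\omega(t))=\int\wick{a_1^*Oa_1}.
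\]
This is the sum of $B(uOs)+B(uOs)^*$ and of a part that commutes with $\cN$ and is bounded by $\cN$. By \eqref{Bf}, $Y=O(\nu+\sqrt{N(\nu+1)})$. Therefore $\|Y^\ell1_{\cN\le M'}\|\le C(NM')^{\ell/2}$. As $\sqrt{NM}=N\hbar$, we get
\[
\|1_{|Y|>N\hbar}\Psi\|\le\|1_{\cN>M'}\Psi\|+(NM)^{-\ell/2}\|Y^\ell1_{\cN\le M'}\Psi\|\le C\hbar^{\delta\ell/4}.
\]

The inequality $R_N(0)\le N^K\mathbf R_{\omega(0)}$ is preserved by the evolution. Hence the event $|Y|>N\hbar$ has probability at most $CN^K\hbar^{\delta\ell/2}$ in the state $R_N(t)$. For $\ell$ large, this is at most $C\hbar^2$. On $N$-particle states $|Y|\le CN$, and so
\be\label{var}
\Tr\Big(R_N(t)\big(N^{-1}\dG(O)-\Tr(O\omega(t)/N)\big)^2\Big)\le C\hbar^2.
\ee
The constant is uniform in $O$, so the trace norm estimate follows by duality.

For the last assertion, we may take the $O_j$ self-adjoint by linearity. The expectation of $O_1\otimes\dots\otimes O_n$ differs by $O(n^2/N)$ from that of $\prod_jN^{-1}\dG(O_j)$. Using \eqref{var} and the Cauchy--Schwarz inequality, replace these factors by $\Tr(O_j\omega(t)/N)$ one at a time, starting from the right. Each replacement costs at most $C\hbar$.\qed

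\section{Proof of Theorem \ref{T3}}

If $\hbar\ge N^{-1/3}$, the result follows from Theorem \ref{T1} with $\ell=2$. Assume from now on that $\hbar\le N^{-1/3}$. We use the notation of Steps 1 and 2 of Section \ref{S-T1}. By \eqref{res}, $\sqrt N\|r\|\le CN^{-1/6}$.

\subsection{Step 1: an Approximate Dynamics}

For $L\ge1$, let $\cA_L$ and $\cX_L$ be defined by \eqref{AX}, with the integrals restricted to $|k|\le L$. Let $\tilde\Psi$ solve
\[
i\partial_t\tilde\Psi=\tilde\cL\tilde\Psi,\qquad\tilde\cL:=\dG(\tilde h)+\cX_L+\cA_L+\cA_L^*,\qquad\tilde\Psi(0)=\Psi(0)=\phi(0)^{\otimes N}.
\]
Denote expectations in $\tilde\Psi$ by $\tilde\bE$. One has $|\hat V|\mu\le C|k|^{\alpha-2}$, which is square integrable at infinity because $\alpha<1/2$. Lemmas \ref{L-Bessel} and \ref{L-Pair} give
\be\label{AL}
\cA_L=O(\nu+1),\qquad\cA-\cA_L,\ \ \cX-\cX_L=O\big(L^{\alpha-1/2}(\nu+1)\big).
\ee
In view of \eqref{qdot}, only $\cA_L+\cA_L^*$ changes $\cN$. Gronwall's inequality then gives $\tilde\bE[(\cN+1)^j]\le C_j$ for every $j$.

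\subsection{Step 2: Regularity of the Approximation}

Let $H_{(j)}:=1+|\xi|^{2j}+|y|^{2j}$ and $\cY_j:=\dG(qH_{(j)}q)$. Then $\pm i[h,H_{(j)}]\le C_jH_{(j)}$. Indeed, $i[\sfT,H_{(j)}]=2j|y|^{2j-2}\xi\cdot y$. Also, $[\bar w,|\xi|^{2j}]$ is a differential operator in $x$ of order $2j-1$, whose coefficients and their $x$-derivatives are bounded by $C|y|$.

The operator $q[\tilde h-h,H_{(j)}]q$ is bounded, since $\phi\in\cS$. The operators $\cA_L$ and $\cX_L$ are built from the vectors $q\sigma_k\phi$ and $q\tau_k\phi$ with $|k|\le L$. The images of these vectors under $H_{(j)}$ have norm at most $CL^{2j+1}$. So the commutators of $\cA_L$ and $\cX_L$ with $\cY_j$ are $O(L^{2j+3}(\nu+1))$. The same bounds show that the dynamics preserves the form domain of $\cY_j$, and that
\[
\frac d{dt}\tilde\bE[\cY_j]\le C\,\tilde\bE[\cY_j]+CL^{2j+3}.
\]
Hence $\tilde\bE[\cY_8]\le CL^{19}$. The one-particle inequality $\varsigma H_{(4)}\le\varsigma^2+CH_{(8)}$, used with $\varsigma=(\nu+1)^2$, now gives
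\be\label{Y}
\tilde\bE[(\cN+1)^2\cY_4]\le\tilde\bE[(\cN+1)^5]+C\,\tilde\bE[\cY_8]\le CL^{19}.
\ee

\subsection{Step 3: Conclusion}

We have $|\bar w|\le C|y|$ and
\[
w_{12}=\int_{-1/2}^{1/2}(y_1-y_2)\cdot\nabla V\big(x_1-x_2+\tau\hbar(y_1-y_2)\big)\,d\tau.
\]
Here $\nabla V$ is bounded in $L^2+L^\infty$, and $H^2(\bR^3)\subset L^\infty$. It follows that
\[
W_{12}^2\le C\la y_1\ra^2\la y_2\ra^2\la\xi_1\ra^4\le C\big((H_{(4)})_1+(H_{(4)})_2\big),
\]
uniformly in $\hbar$. If $\cN\Phi=\nu\Phi$, this implies
\[
\sum_{j\ne l}\|W_{jl}q_jq_l\Phi\|^2\le C\nu\|\cY_4^{1/2}\Phi\|^2,\qquad\sum_{j\ne l}\|W_{jl}p_jq_l\Phi\|^2\le CN\|\cY_4^{1/2}\Phi\|^2.
\]
Apply the Cauchy--Schwarz inequality to the sums defining $\cC$, $\cC^*$ and $\cQ$, using $\sum_{j\ne l}p_jq_l\le N\cN$, $\sum_{j\ne l}q_jq_l\le\cN^2$ and $\cN\le N$. We get
\[
\|(\cC+\cC^*+\cQ)\Phi\|\le CN^{-1/2}\|(\cN+1)\cY_4^{1/2}\Phi\|,
\]
first on each eigenspace of $\cN$ and then in general.

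Combine this with \eqref{dec}, \eqref{AL} and \eqref{Y}. By Duhamel's formula,
\[
\|\Psi(t)-\tilde\Psi(t)\|\le\int_0^T\|(\cL-\tilde\cL)\tilde\Psi\|\,dt\le C\big(L^{\alpha-1/2}+L^{10}N^{-1/2}+N^{-1/6}\big).
\]
For $L=N^{1/21}$, the right-hand side is at most $CN^{-\gamma}$ with $\gamma:=(1-2\alpha)/42$. Since $\cN\le N$,
\[
\bE[\cN]/N\le2\tilde\bE[\cN]/N+2\|\Psi-\tilde\Psi\|^2\le CN^{-2\gamma}.
\]
The theorem follows from \eqref{toTr}.\qed

\begin{thebibliography}{99}

\bibitem{AL} D. Ars\'enio, N. Lerner: \textit{An energy method for averaging lemmas}, arXiv:2006.16058.

\bibitem{Bach} V. Bach: \textit{Error bound for the Hartree--Fock energy of atoms and molecules}, Commun. Math. Phys. \textbf{147} (1992), 527--548.

\bibitem{BJPSS} N. Benedikter, V. Jak\v si\'c, M. Porta, C. Saffirio, B. Schlein: \textit{Mean-field evolution of fermionic mixed states}, Comm. Pure Appl. Math. \textbf{69} (2016), 2250--2303.

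\bibitem{BPS} N. Benedikter, M. Porta, B. Schlein: \textit{Mean-field evolution of fermionic systems}, Commun. Math. Phys. \textbf{331} (2014), 1087--1131.

\bibitem{BDJ} D. Bresch, M. Duerinckx, P.-E. Jabin: \textit{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.

\bibitem{CLL} L. Chen, J. Lee, M. Liew: \textit{Convergence towards the Vlasov--Poisson equation from the $N$-fermionic Schr\"odinger equation}, arXiv:2104.05465.

\bibitem{CLS} J. J. Chong, L. Lafleche, C. Saffirio: \textit{From many-body quantum dynamics to the Hartree--Fock and Vlasov equations with singular potentials}, arXiv:2103.10946.

\bibitem{DJ} M. Duerinckx, P.-E. Jabin: \textit{Approximate Liouville flow method for mean field}, arXiv:2612.40996.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis: \textit{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

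\bibitem{GMP} F. Golse, C. Mouhot, T. Paul: \textit{On the mean field and classical limits of quantum mechanics}, Commun. Math. Phys. \textbf{343} (2016), 165--205.

\bibitem{GP} F. Golse, T. Paul: \textit{The Schr\"odinger equation in the mean-field and semiclassical regime}, Arch. Ration. Mech. Anal. \textbf{223} (2017), 57--94.

\bibitem{GP22} F. Golse, T. Paul: \textit{Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction}, Comm. Pure Appl. Math. \textbf{75} (2022), 1332--1376.

\bibitem{GPP} F. Golse, T. Paul, M. Pulvirenti: \textit{On the derivation of the Hartree equation in the mean field limit: uniformity in the Planck constant}, arXiv:1606.06436.

\bibitem{GLW} G. Guo, H. Liang, Z. Wang: \textit{Quantum relative entropy and the mean-field limit}, arXiv:2605.08652.

\bibitem{HL} Z. He, Z. Lin: \textit{The mean-field limit for the three-dimensional Coulomb system with independent initial data}, arXiv:2612.42283.

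\bibitem{JLT} P.-E. Jabin, H.-Y. Lin, E. Tadmor: \textit{Commutator method for averaging lemmas}, arXiv:2003.05047.

\bibitem{KP} A. Knowles, P. Pickl: \textit{Mean-field dynamics: singular potentials and rate of convergence}, Commun. Math. Phys. \textbf{298} (2010), 101--138.

\bibitem{LS} L. Lafleche, C. Saffirio: \textit{Strong semiclassical limit from Hartree and Hartree--Fock to Vlasov--Poisson equation}, arXiv:2003.02926.

\bibitem{LNS} M. Lewin, P. T. Nam, B. Schlein: \textit{Fluctuations around Hartree states in the mean-field regime}, Amer. J. Math. \textbf{137} (2015), 1613--1650.

\bibitem{LW} H. Liang, Z. Wang: \textit{Purified projection method and Uhlmann fidelity for mixed Hartree dynamics}, arXiv:2605.28685.

\bibitem{LP} P.-L. Lions, T. Paul: \textit{Sur les mesures de Wigner}, Rev. Mat. Iberoamericana \textbf{9} (1993), 553--618.

\bibitem{NN} P. T. Nam, T. T. Nguyen: \textit{Propagation of chaos with singular potentials: a weighted duality approach}, arXiv:2611.25687.

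\bibitem{NS} H. Narnhofer, G. Sewell: \textit{Vlasov hydrodynamics of a quantum mechanical model}, Commun. Math. Phys. \textbf{79} (1981), 9--24.

\bibitem{Pf} K. Pfaffelmoser: \textit{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data}, J. Differential Equations \textbf{95} (1992), 281--303.

\bibitem{Pickl} P. Pickl: \textit{A simple derivation of mean field limits for quantum systems}, Lett. Math. Phys. \textbf{97} (2011), 151--164.

\bibitem{PRSS} M. Porta, S. Rademacher, C. Saffirio, B. Schlein: \textit{Mean field evolution of fermions with Coulomb interaction}, J. Stat. Phys. \textbf{166} (2017), 1345--1364.

\bibitem{Sch} J. Schaeffer: \textit{Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1313--1335.

\bibitem{Spohn} H. Spohn: \textit{On the Vlasov hierarchy}, Math. Methods Appl. Sci. \textbf{3} (1981), 445--455.

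\bibitem{Zw} M. Zworski: ``Semiclassical Analysis'', Amer. Math. Soc., Providence (RI), 2012.

\end{thebibliography}
\end{document}
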